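\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\newcommand{\re}{\operatorname{Re}}
\newcommand{\sn}{\operatorname{sn}}
\newcommand{\cn}{\operatorname{cn}}
\newcommand{\dn}{\operatorname{dn}}
\newcommand{\ft}{\mathsf t}
\newcommand{\fs}{\mathsf s}
\newcommand{\wt}{\widetilde}
\newcommand{\odd}{\sum_{n\ \mathrm{odd}}}

\begin{document}

\title{\bf Closed formula for the spontaneous magnetization\\ at the corner of an Ising wedge}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The corner magnetization of the planar Ising model is the mean spin, below the critical temperature $T_c$, at the apex of a wedge with free sides. We compute it in closed form for isoradial wedges of any opening $\Theta\in]0,2\pi[$, together with the generating function of the magnetizations along the sides. We also prove, for every sector of the square lattice, that it is of order $(T_c-T)^{\pi/(2\Theta)}$, as predicted in 1984 by Barber, Peschel and Pearce and by Cardy.
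\end{abstract}

\noindent{\it AMS Subject Classification: primary 82B20; secondary 82B23, 30E25, 33E05}

\section{Introduction}

A ferromagnet is less ordered at its boundary than in its bulk, and less still at a convex corner. This article computes the effect for the planar Ising model. Let $G$ be an infinite graph filling a sector of opening $\Theta$, with couplings $J_e>0$. Spins $\sigma_v=\pm1$ sit on its vertices, with the weight $\exp(\sum_{e=vv'}J_e\sigma_v\sigma_{v'})$. We denote by $\langle\cdot\rangle$ the limit of the states in which the spins outside a large disc equal $+1$. Nothing is imposed on the sides of the sector. The \emph{corner magnetization} is
\[
m_0=\langle\sigma_{\mathrm{apex}}\rangle .
\]

For $\Theta=\pi$ this is the boundary magnetization of McCoy and Wu \cite{MW}. In 1984, Barber, Peschel and Pearce \cite{BPP} proposed that in general
\begin{equation}\label{conj}
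m_0\ \text{is of order}\ (T_c-T)^{\pi/(2\Theta)}\ \text{as}\ T\uparrow T_c,
\end{equation}
in agreement with Cardy's argument \cite{Ca} based on conformal invariance. For the quadrant of the square lattice, Kaiser and Peschel \cite{KP} conjectured that $m_0=1-(\coth J_1-1)(\coth J_2-1)/2$, and Abraham and Latr\'emoli\`ere \cite{AL} proved it. The survey \cite{Pl} records the right angle as the only corner that has been completely solved, and we know of no other since.

The work closest to ours is that of Davies and Peschel \cite{DP}. They obtained formulas for further corners of the anisotropic square lattice from functional equations for corner transfer matrices and vertex operators. That approach takes for granted the existence of these operators in infinite volume and their analyticity in the spectral parameters.

We prove here one formula for all the angles $\Theta\in]0,2\pi[$, convex or not, and all temperatures below $T_c$ (Theorem~\ref{main}). It holds for Baxter's $Z$-invariant model \cite{Ba} in wedges bounded by zigzags. These include the square lattice cut along axes or diagonals and the triangular lattice cut along its axes. The formula gives (\ref{conj}) with its exact amplitude. For sectors of $\mathbb Z^2$ whose sides have other slopes we have no formula, but we prove (\ref{conj}) for all of them (Theorem~\ref{sector}).

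The method comes from the enumeration of Gessel's walks by Kurkova and Raschel \cite{KR}, which builds on \cite{FIM}. Those authors begin with an equation linking two boundary generating functions on an elliptic curve. They continue both functions beyond their discs of convergence and reach a boundary value problem (BVP) of Riemann-Carleman type. They solve it by means of a conformal gluing function (CGF), namely a Weierstrass function that shares only one period with the curve.

We shall see that the magnetizations along the two sides of a wedge obey an equation of the same kind. The curve has periods $\omega_1,2\pi$ and the CGF has periods $\omega_1,2\Theta$; for $\Theta=3\pi/4$ their ratio is the $3/4$ of Gessel's walks. Three new difficulties appear. First, the unknown functions have non-constant coefficients, which must be factorized. Second, the equation is homogeneous, so its solution must be normalized by another argument. Third, the BVP only gives $m_0$ as the inverse of an integral. We evaluate that integral by letting the angles vary in the complex plane. The symmetries used there are of the kind found in \cite{DP}, and the CGF supplies the analyticity that turns them into a proof.

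\section{Reduction to a boundary value problem}\label{reduc}

\noindent{\bf Assumption.} We fix an elliptic modulus $k\in]0,1[$, with complementary modulus $k'$ and complete integrals $\mathbf K,\mathbf K'$. We write
\[
\lambda=\mathbf K/\mathbf K',\qquad \omega_1=2\pi\imath/\lambda,\qquad u_0=\pi/2+\omega_1/2,\qquad \hat u=\mathbf Ku/\pi .
\]
Sums over $n$ run over positive integers.

\medskip

For $\theta\in]0,\pi[$, the \emph{zigzag} $Z(\varphi,\theta)$ of direction $\varphi$ is the path issued from $0$ whose steps are alternately $e^{\imath(\varphi-\pi/2+\theta)}$ and $e^{\imath(\varphi+\pi/2-\theta)}$.

\begin{defn}\label{wedge}
Let $\Theta\in]0,2\pi[$ and $\theta,\wt\theta\in]0,\pi/2]$ be such that
\[
\gamma=(\pi-\Theta+\theta+\wt\theta)/2\geq0 .
\]
Let $D$ be the closed region bounded by $Z(0,\theta)$ and $Z(\Theta,\pi-\wt\theta)$ that contains the sector $\{0\leq\arg z\leq\Theta\}$. A \emph{rhombic wedge} of type $(\Theta,\theta,\wt\theta)$ is a side-to-side tiling of $D$ by unit rhombi, with angles bounded away from $0$, having the following property. There are zigzags made of sides of rhombi, with directions $0=\varphi_0<\dots<\varphi_r=\Theta$ and $\varphi_{i+1}-\varphi_i<\pi$, of which the first and the last are the two above.
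\end{defn}

For $\Theta<\pi$ one can take $r=1$. Colour the vertices of the tiling alternately black and white, the origin being black. The black diagonals of the rhombi form the graph $G$. If the rhombus of an edge $e$ has the angle $2\delta$ at its black vertices, the $Z$-invariant coupling \cite{Ba,BdTR} is given by
\begin{equation}\label{J}
\tanh J_e=\sn\hat\delta\,\dn\hat\delta/\cn\hat\delta .
\end{equation}
As $k$ goes from $0$ to $1$, $J_e$ goes from its critical value $J_e^c$ to $\infty$, and $J_e-J_e^c\sim2(k/4)^2\sin\delta$ as $k\to0$.

The main examples are obtained by keeping the edges of a lattice that lie in a closed sector with apex at a vertex. For the isotropic square lattice, $\delta=\pi/4$, and a side has $\theta=\pi/4$ if it follows an axis and $\theta=\pi/2$ if it follows a diagonal. For the isotropic triangular lattice cut along its axes, $\delta=\pi/6$ and $\theta=\wt\theta=\pi/3$. Lattices of rectangles and of acute triangles, which carry anisotropic couplings, provide every $\Theta\in]0,2\pi[$.

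We need the three functions
\[
\ft(u)=\sqrt{k'}\,\frac{\sn\hat u}{\cn\hat u},\qquad
\fs(u)=\frac{\sqrt{k'/k}}{\cn\hat u},\qquad
\nu(u)=\frac{\ft(u)}{\fs(u)}=\sqrt k\,\sn\hat u .
\]
To a side with parameter $\theta$ we attach
\begin{align*}
x(u)&=\frac{\ft(u+\pi/2-\theta)}{\ft(u+\pi/2+\theta)},&
\kappa(\theta)&=\nu(\pi)\nu(\pi\pm\theta)=k\,\frac{\cn\hat\theta}{\dn\hat\theta},\\
\rho(u)&=\nu(u+\pi/2)\,\ft(u+\pi/2-\theta),&
\eta(u)&=\fs(u+\pi/2-\theta).
\end{align*}
A tilde indicates that $\theta$ is replaced by $\wt\theta$.

\begin{lem}\label{jac}
These functions have the following properties.
\begin{enumerate}
\item $\ft,\nu$ are odd, $\fs$ is even and $\ft(u+\pi)=-1/\ft(u)$. The shift by $2\pi$ changes the sign of $\fs,\nu$, and the shift by $\omega_1$ that of $\fs,\ft$. Also $\nu(u+\omega_1/2)=1/\nu(u)$ and $\ft(u+\omega_1/2)=\imath\sqrt{k'}/\dn\hat u$. Modulo $2\pi$ and $\omega_1$, the only zero of $\ft,\nu$ is $0$, the only pole of $\ft,\fs$ is $\pi$, and the only pole of $\nu$ is $\omega_1/2$.
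\item With $J_e$ as in (\ref{J}), we have
\begin{align}
\fs(z-\delta)-\fs(z+\delta)&=\nu(z)\big[\ft(z-\delta)-\ft(z+\delta)\big]/\kappa(\delta)\label{add1}\\
&=-\tanh J_e\ \ft(z-\delta)\ft(z+\delta)\big[\fs(z-\pi-\delta)+\fs(z-\pi+\delta)\big].\label{add2}
\end{align}
\item For $|\re z|<\pi$ and $|\re z|<\pi/2$ respectively,
\begin{equation}\label{series}
\log\nu(\pi+z)=-2\odd\frac{\cosh n\lambda z}{n\sinh n\lambda\pi},\qquad
\log\ft\Big(\frac\pi2+z\Big)=\frac{\lambda z}2+\sum_n\frac{\sinh n\lambda z}{n\cosh(n\lambda\pi/2)} .
\end{equation}
\item For $\theta\in]0,\pi[$, the function $x$ is even and maps the cylinder $\{|\re u|<\pi/2\}/\omega_1\mathbb Z$ two-to-one onto the unit disc. Moreover $x(u_0)=1$.
\end{enumerate}
\end{lem}

\begin{proof}
The first three items are the translation formulas, the addition formulas and the product expansions in the nome $e^{-\pi\lambda}$ of Jacobi's functions, see Chapters 21 and 22 of \cite{WW}. By the first one, $x(u)=-\ft(u+\pi/2-\theta)\ft(u-\pi/2+\theta)$. So $x$ is even, and is holomorphic with two zeros on the cylinder. It is real on $\mathbb R$ and satisfies $x(\pi-u)=1/x(u)$, hence has modulus one on the boundary. Finally $x(u_0)=\dn(\mathbf K+\hat\theta)/\dn(\mathbf K-\hat\theta)=1$.
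\end{proof}

Let $m_j$ and $\wt m_j$ be the magnetizations at the boundary vertices $v_j=2j\sin\theta$ and $\wt v_j=2je^{\imath\Theta}\sin\wt\theta$. Our unknowns are $m_0$ and the generating functions
\[
B(u)=\frac{1-x(u)}{\kappa(\theta)}\sum_{j\geq1}m_j\,x(u)^{j-1},\qquad
\wt B(u)=\frac{1-\wt x(u)}{\kappa(\wt\theta)}\sum_{j\geq1}\wt m_j\,\wt x(u)^{j-1}.
\]
They are even, $\omega_1$-periodic and holomorphic for $|\re u|<\pi/2$. Put
\[
g(u)=\eta(u)+\wt\eta(\Theta-u).
\]
The next theorem is all that the exact solution needs from the Ising model. It is proved in Section~\ref{cont}.

\begin{thm}\label{continuation}
The functions $B$ and $\wt B$ extend holomorphically to the strip $|\re u|<\pi/2+\min(\Theta,\pi)$. Whenever $u$ and $\Theta-u$ lie in this strip,
\begin{equation}\label{FE}
\rho(u)B(u)+\wt\rho(\Theta-u)\wt B(\Theta-u)=m_0\,g(u).
\end{equation}
In addition, $m_j\to\kappa(\theta)$ as $j\to\infty$, and $B(u_0)=1$. If $\theta<\Theta$, then $B(\pi/2+\theta)=m_0/\kappa(\theta)$.
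\end{thm}

We shall study (\ref{FE}) for complex angles as well.

\begin{defn}\label{problem}
A triple $(\Theta,\theta,\wt\theta)\in]0,2\pi[\times\mathbb C^2$ is \emph{admissible} if $\re\theta<\pi$, $\re\wt\theta<\pi$ and if, for some $c\in]0,\Theta[$,
\[
|c-\re\theta|<\pi/2,\qquad|\Theta-c-\re\wt\theta|<\pi/2 .
\]
The associated BVP asks for even $\omega_1$-periodic functions $B_1$ and $\wt B_1$, holomorphic near $\{|\re u|\leq c\}$ and $\{|\re u|\leq\Theta-c\}$ respectively, such that
\begin{equation}\label{BVP}
\rho(u)B_1(u)+\wt\rho(\Theta-u)\wt B_1(\Theta-u)=g(u),\qquad\re u=c .
\end{equation}
\end{defn}

This is a problem of Riemann-Carleman type on the cylinder $\{0\leq\re u\leq\Theta\}/\omega_1\mathbb Z$: Equation (\ref{BVP}) is a jump condition, while the parities are Carleman conditions on the two boundary circles. The admissible triples form an open convex set, which contains the type of every rhombic wedge with $\gamma>0$.

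\section{Results}

Let $w$ be the Weierstrass function with periods $\omega_1$ and $2\Theta$. It maps the interior of the above cylinder conformally onto the sphere cut along two segments. Since $w(-u)=w(u)=w(2\Theta-u)$, it glues each boundary circle to itself, and it is our CGF. Define also
\begin{align*}
f_n&=\frac{\cosh n\lambda\theta+\mathbf 1_{n\ \mathrm{odd}}}{\cosh(n\lambda\pi/2)},\qquad
L(u)=-\sum_n\frac{f_n\cosh n\lambda(\Theta-u)+\wt f_n\cosh n\lambda u}{n\sinh n\lambda\Theta},\\
E(u)&=e^{-\lambda u/2}\prod_{l\geq0}\big(1-e^{-\lambda(2l\Theta+u)}\big)^{-2}\big(1-e^{-\lambda((2l+2)\Theta-u)}\big)^{-2},\qquad\Xi=Ee^{L},\\
B_0(u)&=\exp\bigg(2\odd\frac{\sinh(n\lambda(\Theta-\pi)/2)\,\cosh n\lambda u}{n\,\sinh n\lambda\pi\,\sinh(n\lambda\Theta/2)}\bigg).
\end{align*}

\begin{thm}\label{integral}
Consider a rhombic wedge. If $\gamma>0$, then for $c$ as in Definition~\ref{problem} and $0<\re u<c$,
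\begin{equation}\label{int}
B(u)=m_0\,\frac{\Xi(u)}{\rho(u)}\ \frac1{2\pi\imath}\int_c^{c+\omega_1}\frac{g(z)}{\Xi(z)}\,\frac{w'(z)}{w(z)-w(u)}\,\mathrm dz .
\end{equation}
If $\gamma=0$, then $B(u)=B_0(u)/B_0(u_0)$. The function $\wt B$ is obtained by exchanging $\theta$ and $\wt\theta$.
\end{thm}

The only quantity left unknown is $m_0$. Its value is our main result.

\begin{thm}\label{main}
In every rhombic wedge of type $(\Theta,\theta,\wt\theta)$ and for every $k\in]0,1[$, the corner magnetization equals
\begin{equation}\label{M}
M(\Theta,\theta,\wt\theta)=\exp\bigg(-2\odd\frac{\cosh(n\lambda\theta/2)\,\cosh(n\lambda\wt\theta/2)}{n\,\cosh(n\lambda\pi/2)\,\sinh(n\lambda\Theta/2)}\bigg).
\end{equation}
\end{thm}

\begin{cor}\label{coro}
\begin{enumerate}
\item As $k\to0$ we have $m_0\sim\mathcal A\,(k/4)^{\pi/\Theta}$, where
\[
\log\mathcal A=\int_0^\infty\bigg[\frac2{\Theta t}-\frac{\cosh(t\theta/2)\cosh(t\wt\theta/2)}{\cosh(t\pi/2)\sinh(t\Theta/2)}\bigg]\frac{\mathrm dt}t .
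\]
Since $J_e-J_e^c$ is of order $k^2$, the law (\ref{conj}) holds.
\item For the sectors of the isotropic square and triangular lattices described in Section~\ref{reduc}, $m_0$ is an algebraic function of $e^{-2J}$.
\end{enumerate}
\end{cor}

For the order of magnitude alone, the sides need not be zigzags.

\begin{thm}\label{sector}
Let $W$ be a closed sector of opening $\Theta\in]0,2\pi[$, with any apex and any orientation. Let $G$ consist of the edges of $\mathbb Z^2$ contained in $W$, each with coupling $J$, and let $v$ be a vertex of its infinite component. Let $\sinh2J_c=1$. There is a constant $C=C(W,v)$ such that for $J_c<J\leq J_c+1$,
\[
C^{-1}(J-J_c)^{\pi/(2\Theta)}\leq\langle\sigma_v\rangle\leq C\,(J-J_c)^{\pi/(2\Theta)} .
\]
\end{thm}

\begin{rem}\label{examples}{\rm
On the isotropic lattices, (\ref{M}) reads
\begin{equation}\label{prod}
m_0=\prod_{l\geq1}\Big(\frac{1-y^l}{1+y^l}\Big)^{r_l},\qquad R(y)=\sum_lr_ly^l .
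\end{equation}
For the square lattice and $\Theta=j\pi/4$, we have $y=e^{-\lambda\pi/4}$ and
\[
(1+y^4)(1-y^j)R(y)=\begin{cases}y^{1+j/2}(1+y)^2&\text{for two axes,}\\ y^{(j+1)/2}(1+y)(1+y^2)&\text{for an axis and a diagonal,}\\ y^{j/2}(1+y^2)^2&\text{for two diagonals.}\end{cases}
\]
With $\xi=e^{-2J}=y-y^3+\cdots$, the angle $3\pi/4$ gives $m_0=1-2\xi^2-2\xi^3-4\xi^4+\cdots$, as does a direct low-temperature expansion. For the triangular lattice and $\Theta=j\pi/3$,
\[
y=e^{-\lambda\pi/6},\qquad R(y)=\frac{y^{j+1}(1+y^2)}{(1-y^2+y^4)(1-y^{2j})}.
\]}
\end{rem}

Section~\ref{solve} solves the BVP and proves Theorem~\ref{integral}. Section~\ref{angles} lets the angles vary and proves Theorem~\ref{main} and Corollary~\ref{coro}. We return to the Ising model in Sections~\ref{cont} and~\ref{last}, which contain the proofs of Theorems~\ref{continuation} and~\ref{sector}.

\section{Proof of Theorem~\ref{integral}}\label{solve}

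\begin{prop}\label{unique}
For every admissible triple the BVP has exactly one solution. It does not depend on $c$, and $B_1$ is the right-hand side of (\ref{int}) without the factor $m_0$. The function $B_1$ is holomorphic near $\{|\re u|\leq\pi/2\}$. The number
\[
N(\Theta,\theta,\wt\theta)=B_1(u_0)
\]
is a real-analytic function of the triple, holomorphic in $\theta,\wt\theta$.
\end{prop}

\begin{proof}
{\it Step 1.} We factorize the coefficients. Admissibility ensures that $L$, and the expansion of $\log\rho$ given by (\ref{series}), converge near the line $\re u=c$. In both series the term of index $n$ is a combination of $\cosh n\lambda u$ and $\sinh n\lambda u$, and in both the coefficient of $\sinh n\lambda u$ is $f_n/n$. Thus $L(u)+\lambda u/2-\log\rho(u)$ is a constant plus a series in the $\cosh n\lambda u$. Since it converges near $\re u=c$, it converges near the whole strip $|\re u|\leq c$.

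Next, $e^{-\lambda u/2}E(u)$ is even and periodic. On that strip it has no zero, and its only poles are double poles at $\omega_1\mathbb Z$. The same is therefore true of $\Xi/\rho$.

Likewise $e^{\lambda u/2}E(u)$ is invariant under $u\mapsto2\Theta-u$. It follows that $\Xi(u)/\wt\rho(\Theta-u)$ is periodic, invariant under this reflection, and has neither zero nor pole for $|\re u-\Theta|\leq\Theta-c$.

\medskip

\noindent{\it Step 2.} We glue. The function $w$ maps the line $\re u=c$ onto an analytic Jordan curve. Even periodic functions holomorphic for $|\re u|\leq c$ are exactly the holomorphic functions of $w$ on the closed exterior of this curve, the point $\infty=w(0)$ included. Periodic functions symmetric about $\Theta$ and holomorphic for $|\re u-\Theta|\leq\Theta-c$ correspond in the same way to the closed interior.

Divide (\ref{BVP}) by $\Xi$. By Step 1, the BVP then asks us to write $g/\Xi$, which is analytic on the curve, as the sum of two functions: one holomorphic outside and vanishing at $\infty$, the other holomorphic inside. This decomposition exists, is unique, and is given by the Cauchy integral. This is (\ref{int}). The possible values of $c$ form an interval, in which the contour can be moved freely.

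\medskip

\noindent{\it Step 3.} We continue the solution up to $u_0$. If $c<\pi/2$, write (\ref{BVP}) as
\[
B_1(u)=\frac{\eta(u)}{\rho(u)}+\frac{\wt\eta(\Theta-u)-\wt\rho(\Theta-u)\wt B_1(\Theta-u)}{\rho(u)} .
\]
By Lemma~\ref{jac} and admissibility, the functions $\eta/\rho$, $1/\rho$, $\wt\eta(\Theta-\cdot)$ and $\wt\rho(\Theta-\cdot)$ have no pole for $c\leq\re u\leq\pi/2$. Hence, if $\wt B_1$ is holomorphic for $|\re u|\leq b$ with $b\geq\Theta-c$, then $B_1$ is holomorphic for $|\re u|\leq\min(\pi/2,b+\Theta)$. The same holds with the two functions exchanged, so that $\pi/2$ is reached after finitely many steps.

The Cauchy integrals and all these steps are, locally, analytic in the three parameters. So is $N$.
\end{proof}

If $\gamma>0$, Theorem~\ref{continuation} and the uniqueness just proved give $B=m_0B_1$. This is (\ref{int}). For the remaining case we need two facts.

Put $\varphi_*=(\Theta+\theta-\wt\theta)/2-\pi$, so that $g(u)=\fs(u-\varphi_*-\gamma)-\fs(u-\varphi_*+\gamma)$, and
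\[
P(u)=\ft(u+\pi/2-\theta)\,\ft(u+\pi/2-\Theta+\wt\theta).
\]
Apply (\ref{add1}) to $g$ and divide (\ref{BVP}) by $\ft(\Theta-u+\pi/2-\wt\theta)$. It becomes
\begin{equation}\label{BVP2}
\nu(u+\pi/2)P(u)B_1(u)+\nu(\Theta-u+\pi/2)\wt B_1(\Theta-u)=\frac{\nu(u-\varphi_*)}{\kappa(\gamma)}\big[P(u)+1\big].
\end{equation}

\begin{lem}\label{hom}
The function $B_0$ is even, $\omega_1$-periodic, holomorphic and without zeros for $|\re u|<\pi/2+\min(\Theta,\pi)$. It satisfies
\begin{equation}\label{hom1}
\nu(u+\pi/2)B_0(u)=\nu(\Theta-u+\pi/2)B_0(\Theta-u)
\end{equation}
and, for $0\leq\theta<\min(\Theta,\pi)$,
\begin{equation}\label{hom2}
\kappa(\theta)\,B_0(\pi/2+\theta)/B_0(u_0)=M(\Theta,\theta,\Theta-\pi-\theta).
\end{equation}
\end{lem}

\begin{proof}
The first assertion is read off the series. For (\ref{hom1}), take logarithms near $\re u=\Theta/2$, use (\ref{series}), and apply with $t=n\lambda$, for $a=0$ and $a=\pi/2$, the identity
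\[
\cosh t(u-a)-\cosh t(\Theta-u-a)=2\sinh t(u-\Theta/2)\,\sinh t(\Theta/2-a).
\]
For (\ref{hom2}), let $(a,b,b')=(n\lambda/2)(\pi,\theta,\Theta-\pi-\theta)$. As $\cosh n\lambda u_0=-\cosh a$ for odd $n$, the logarithm of the left-hand side is
\[
-\odd\frac{4\cosh b}{n\sinh2a}\cdot\frac{\sinh(a+b+b')\cosh b-\sinh(b+b')\cosh(a+b)}{\sinh(a+b+b')} .
\]
The last numerator equals $\sinh a\cosh b'$, which gives (\ref{hom2}).
\end{proof}

Suppose now that $\gamma=0$. Then $g=0$ and $P=-1$, so (\ref{FE}) reads $\nu(u+\pi/2)B(u)=\nu(\Theta-u+\pi/2)\wt B(\Theta-u)$. With (\ref{hom1}) we get $(B/B_0)(u)=(\wt B/B_0)(\Theta-u)$. Hence $B/B_0$ defines a holomorphic function of $w$ on the whole sphere, and is constant. The constant is fixed by $B(u_0)=1$. \hfill$\square$

\section{Study of the dependence on the angles}\label{angles}

\subsection{Symmetries of the boundary value problem}

The series (\ref{M}) converges for every admissible triple, since $|\re\theta|+|\re\wt\theta|<\pi+\Theta$.

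\begin{prop}\label{NM}
For every admissible triple, $NM=1$.
\end{prop}

\begin{proof}
The admissible set is connected and $NM$ is analytic on it. We may therefore fix $\Theta\in]\pi/2,\pi[$ and suppose that $\re\theta$ and $\re\wt\theta$ lie in $]-\epsilon,\Theta+\epsilon[$, with $\epsilon$ small. These triples are all admissible with $c=\Theta/2$.

\medskip

\noindent{\it Step 1.} The function $NM$ is even in $\theta$ and in $\wt\theta$. This is clear for $M$. Let $|\re\theta|<\epsilon$, and denote by $\rho_-,\eta_-$ the functions attached to $-\theta$. We have $\rho=x\rho_-$ and, by (\ref{add1}), $\eta-\eta_-=(\rho-\rho_-)/\kappa(\theta)$. Consequently
\[
\rho B_1-\eta=\rho_-\big[xB_1-(x-1)/\kappa(\theta)\big]-\eta_- .
\]
The bracket is even, periodic and holomorphic for $|\re u|\leq c$. Together with $\wt B_1$, it is thus the solution of the BVP for $-\theta$. Since $x(u_0)=1$, the value $N$ is unchanged. The same argument for $\wt\theta$ does not modify $B_1$ at all.

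\medskip

\noindent{\it Step 2.} The function $NM$ is invariant under $(\theta,\wt\theta)\mapsto(\Theta-\wt\theta,\Theta-\theta)$. This map preserves $P$, $\varphi_*$ and $\theta-\wt\theta$, and it changes the sign of $d=\theta+\wt\theta-\Theta$. As $\gamma=(\pi+d)/2$, Equation (\ref{BVP2}) shows that it multiplies $N$ by
\[
\frac{\kappa((\pi+d)/2)}{\kappa((\pi-d)/2)}=\exp\bigg(-2\odd\frac{\sinh(n\lambda d/2)}{n\cosh(n\lambda\pi/2)}\bigg).
\]
It divides $M$ by the same quantity, because
\[
\log M=-\odd\frac{\cosh(n\lambda(\Theta+d)/2)+\cosh(n\lambda(\theta-\wt\theta)/2)}{n\cosh(n\lambda\pi/2)\sinh(n\lambda\Theta/2)} .
\]

\noindent{\it Step 3.} The function $NM$ does not depend on $\theta,\wt\theta$. Indeed, by Steps 1 and 2, as a function of $\theta$ it is symmetric about $0$ and about $\Theta$. So it extends to an entire function of period $2\Theta$. It also has the period $2\omega_1$, as do $M$ and the data of the BVP. By Liouville's theorem it is constant. The same applies to $\wt\theta$.

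\medskip

\noindent{\it Step 4.} We compute the constant at $\theta=0$, $\wt\theta=\pi-\Theta$. There
\[
\gamma=\wt\theta,\qquad\nu(u-\varphi_*)=\nu(\Theta-u+\pi/2),\qquad P(u)=-1/\wt x(\Theta-u).
\]
By (\ref{hom1}), for any constant $a$, Equation (\ref{BVP2}) is satisfied by
\[
B_1=aB_0,\qquad\wt B_1=\frac1{\kappa(\wt\theta)}+\frac{aB_0-1/\kappa(\wt\theta)}{\wt x}.
\]
In the strip $|\re u|\leq\Theta/2$, the zeros of $\wt x$ are simple and lie at $\pm(\Theta-\pi/2)$ modulo $\omega_1$. This pair is therefore the solution of the BVP if $aB_0(\Theta-\pi/2)=1/\kappa(\wt\theta)=1/[\nu(\pi)\nu(\Theta)]$. By (\ref{hom1}) at $u=\pi/2$, this condition means $aB_0(\pi/2)=1/\kappa(0)$. Hence
\[
1/N=\kappa(0)B_0(\pi/2)/B_0(u_0)=M(\Theta,0,\pi-\Theta),
\]
by (\ref{hom2}) and the parity of $M$.
\end{proof}

\subsection{Proof of Theorem~\ref{main} and of Corollary~\ref{coro}}

If $\gamma>0$, then $1=B(u_0)=m_0N$, and Proposition~\ref{NM} gives $m_0=M$. If $\gamma=0$, then $\wt\theta=\Theta-\pi-\theta$ and $\theta<\Theta$. Theorems~\ref{continuation} and~\ref{integral} give $m_0=\kappa(\theta)B_0(\pi/2+\theta)/B_0(u_0)$, which is $M$ by (\ref{hom2}). Theorem~\ref{main} is proved.

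Let $h(t)$ be the integrand defining $\log\mathcal A$. It is continuous on $[0,\infty[$ and is $O(t^{-2})$ at infinity. Since $\odd n^{-2}=\pi^2/8$,
\[
\log m_0=-\frac{\pi^2}{2\lambda\Theta}+2\lambda\odd h(n\lambda).
\]
As $k\to0$ we have $\lambda\to0$ and $e^{-\pi/\lambda}\sim(k/4)^2$, while the Riemann sum tends to $\log\mathcal A$. This is the first item of the corollary.

Each function $R$ of Remark~\ref{examples} has only simple poles, located at roots of unity, and satisfies $R(0)=0$ and $R(1/y)=-R(y)$. So $(r_l)$ extends to an even periodic sequence of integers with $r_0=0$. Grouping in (\ref{prod}) the indices congruent to $\pm l$, we see that $m_0^2$ is, up to a constant, a finite product of powers of quotients $\vartheta_1/\vartheta_2$ of Jacobi theta functions at torsion points. It is thus a modular function of $\imath\lambda$ for some congruence subgroup, hence an algebraic function of $k$. By (\ref{J}), $e^{-2J}$ is a non-constant algebraic function of $k$ as well. \hfill$\square$

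\section{Holomorphic continuation of $B$ and $\wt B$}\label{cont}

Here we prove Theorem~\ref{continuation}. The tools are the order-disorder correlations of Kadanoff and Ceva \cite{KC}, see also \cite{CCK}, and the massive exponentials of Boutillier, de Tili\`ere and Raschel \cite{BdTR}. We derive what we need of them, in order to fix the signs. Cutting a non-convex cone into convex ones is an idea used for lattice walks in \cite{RT}.

\medskip

\noindent{\it Step 1.} We introduce a closed form. A \emph{spinor} is a function $\psi(v,\alpha)$, defined when $v$ is black, $\alpha\in\mathbb R$ and $[v,v+e^{\imath\alpha}]$ is a side of a rhombus, with two properties. First, $\psi(v,\alpha+2\pi)=-\psi(v,\alpha)$. Second, for each edge $e$ going from $v$ to $v'$ in the direction $\varphi$, with half-angle $\delta$,
\begin{equation}\label{prop}
\psi(v,\varphi+\delta)-\psi(v,\varphi-\delta)=\tanh J_e\,\big[\psi(v',\varphi+\pi+\delta)+\psi(v',\varphi+\pi-\delta)\big].
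\end{equation}
The product of two spinors is a single-valued function of the side. We regard it as a $1$-form, the sides being oriented from black to white.

This form is closed. By polarization it is enough to consider $\psi^2$. Let $\Delta,\Sigma$ be the difference and the sum of the two values at $v$ in (\ref{prop}), and $\Delta',\Sigma'$ those at $v'$. Applying (\ref{prop}) in both directions gives $\Delta=\Sigma'\tanh J_e$ and $\Delta'=-\Sigma\tanh J_e$. The circulation around the rhombus is $\pm(\Delta\Sigma+\Delta'\Sigma')=0$.

Define $e_u$ on the vertices by $e_u(0)=1$ and $e_u(v+e^{\imath\alpha})=e_u(v)\ft(u-\alpha)$ for black $v$. This is consistent because $\ft(u+\pi)=-1/\ft(u)$. By (\ref{add2}),
\[
\psi_u(v,\alpha)=e_u(v)\,\fs(u-\alpha)
\]
is a spinor.

\medskip

\noindent{\it Step 2.} We build a bounded spinor from the Ising model. For a curve $\ell$ avoiding the black vertices, let $\mu_\ell$ be the product of the $\exp(-2J_e\sigma_v\sigma_{v'})$ over the edges $e=vv'$ that $\ell$ crosses an odd number of times. Choose the continuous determination of $\arg(z-v)$, for $z\notin D$ and $v\in D$, which equals $-\pi/2$ when $v=v_1$ and $z$ is just below $v_1$. Set
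\[
\chi(v,\alpha)=\langle\sigma_v\mu_\ell\rangle,
\]
where $\ell$ runs from outside $D$ to $v+e^{\imath\alpha}$, and $\arg(z-v)$, continued along $\ell$, ends at $\alpha$.

Two curves with the same end differ by a loop. Flipping the spins around which this loop winds an odd number of times shows that $\chi$ is well defined and antiperiodic. Moreover $|\chi|\leq\langle\mu_\ell\rangle\leq1$. Indeed, $\langle\mu_\ell\rangle$ is a limit of ratios of partition functions, and by the high-temperature expansion a ferromagnetic partition function does not increase when some couplings change sign.

To check (\ref{prop}), let $\ell$ reach $v+e^{\imath(\varphi-\delta)}$ without meeting $e$, with $\arg(z-v)$ ending at $\varphi-\delta$. Along $\ell$ we have $|\arg(z-v')-\arg(z-v)|<\pi$, so $\arg(z-v')$ ends at $\varphi-\pi+\delta$. Prolong $\ell$ across $e$ into a curve $\ell'$. The two arguments become $\varphi+\delta$ and $\varphi-\pi-\delta$. Then (\ref{prop}) is the expectation of the identity
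\[
\sigma_v(\mu_{\ell'}-\mu_\ell)=-\tanh J_e\ \sigma_{v'}(\mu_{\ell'}+\mu_\ell).
\]

The white vertices of the boundary are reached without crossing any edge. Therefore, on the two boundary zigzags,
\begin{equation}\label{bdry}
\chi(v_j,-\pi/2\pm\theta)=m_j,\qquad\chi(\wt v_j,\Theta-3\pi/2\mp\wt\theta)=\wt m_j,
\end{equation}
where $\wt m_0=m_0$ and only the upper signs occur for $j=0$.

\medskip

\noindent{\it Step 3.} We integrate $\chi\psi_u$ along the zigzags of Definition~\ref{wedge}. On the sides of $Z(0,\theta)$, the spinor $\psi_u$ takes the values $x^j\fs(u+\pi/2-\theta)$, $j\geq0$, and $x^j\fs(u+\pi/2+\theta)$, $j\geq1$. For any $\theta\in]0,\pi[$, these are holomorphic for $|\re u|<\pi/2$, since $x$ vanishes at the pole $\pi/2-\theta$. They also decay exponentially in $j$. After a rotation, we see that the integral $\Phi_i(u)$ of $\chi\psi_u$ along the zigzag of direction $\varphi_i$ is holomorphic for $|\re u-\varphi_i|<\pi/2$.

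We claim that $\Phi_i=\Phi_{i+1}$ on the intersection of their strips, which is not empty. It is enough to take $u\in\mathbb R+\omega_1/2$. Outside some disc, the two zigzags bound a region $S\subset D$ on which the scalar product with $e^{\imath\re u}$ is bounded below. A step in the direction $\alpha$, from a vertex of either colour, multiplies $|e_u|$ by $|\ft(u-\alpha)|$.

As the angles of the rhombi are bounded away from $\pi$, there is $\epsilon>0$ such that each interior vertex has a side whose direction is within $\pi/2-\epsilon$ of $\re u+\pi$. A step along this side lowers the scalar product by at least $\sin\epsilon$. By Lemma~\ref{jac}, it also multiplies $|e_u|$ by at least a fixed number larger than one. Starting from a vertex $z\in S$, such steps lead, after some number $l$ of them, to a vertex $z'$ of the disc or of one of the two zigzags. Hence, for some $\epsilon'>0$,
\[
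|e_u(z)|\leq Ce^{-\epsilon'(l+|z'|)}\leq Ce^{-\epsilon'|z|}.
\]
The form $\chi\psi_u$ is thus absolutely summable on $S$, and its integral along a distant simple path joining the two zigzags in $S$ tends to $0$. As it is closed and $D$ is simply connected, the claim follows.

The $\Phi_i$ therefore define one function $\Phi$, holomorphic for $-\pi/2<\re u<\Theta+\pi/2$. By (\ref{add1}),
\begin{equation}\label{bj}
\psi_u(v_j,-\pi/2+\theta)-\psi_u(v_j,-\pi/2-\theta)=-\rho(u)(1-x)x^{j-1}/\kappa(\theta).
\end{equation}
Using (\ref{bdry}), and making the same computation on the other side, we find for $|\re u|<\pi/2$
\begin{equation}\label{Phi}
\Phi(u)=m_0\eta(u)-\rho(u)B(u),\qquad-\Phi(\Theta-u)=m_0\wt\eta(u)-\wt\rho(u)\wt B(u).
\end{equation}
The functions $1/\rho$ and $\eta/\rho=1/[\nu(u+\pi/2)\nu(u+\pi/2-\theta)]$ are holomorphic for $0<\re u<3\pi/2$. So (\ref{Phi}) provides the continuation of $B$ and $\wt B$, as well as Equation (\ref{FE}). At $u=\pi/2+\theta$ we have $1/\rho=0$ and $\eta/\rho=1/\kappa(\theta)$, which gives the value of $B$ at this point when $\theta<\Theta$.

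\medskip

\noindent{\it Step 4.} We determine $B(u_0)$. As a function of $x$, $B$ is now holomorphic near the closed unit disc. Hence $m_j$ has a limit $m_\infty$, and $B(u_0)=m_\infty/\kappa(\theta)$. Since $\rho(u_0)=\eta(u_0)/\kappa(\theta)$,
\begin{equation}\label{n1}
\Phi(u_0)=\eta(u_0)\big[m_0-m_\infty/\kappa(\theta)^2\big].
\end{equation}

For $l\geq1$, draw a cut from $v_l$ to infinity outside $D$. Define $\chi_l(v,\alpha)=\pm\langle\sigma_{v_l}\sigma_v\mu_\ell\rangle$ as in Step 2, where $\ell$ now starts on the side of the cut that borders the apex, and the sign changes at each crossing of the cut. The argument of Step 2 shows that $\chi_l$ is a spinor bounded by one. In the first formula of (\ref{bdry}), $m_j$ is replaced by $\langle\sigma_{v_l}\sigma_{v_j}\rangle$ for $j<l$, by $-\langle\sigma_{v_l}\sigma_{v_j}\rangle$ for $j>l$, and by $\mp1$ for $j=l$. Step 3 attaches to $\chi_l$ a holomorphic function $\Phi^{(l)}$.

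The state $\langle\cdot\rangle$ is extremal, so $\langle\sigma_{v_j}F\rangle\to m_\infty\langle F\rangle$ as $j\to\infty$, for every local function $F$. Let $u$ tend to $u_0$ horizontally from the left, so that $x\uparrow1$. By (\ref{bj}) and Abel's theorem,
\begin{equation}\label{n2}
\Phi^{(l)}(u_0)=\eta(u_0)\big[\langle\sigma_{v_l}\sigma_{v_0}\rangle-2+m_lm_\infty/\kappa(\theta)^2\big].
\end{equation}
On the other hand, $\Phi^{(l)}(u_0)$ is an absolutely convergent integral along the zigzag of direction $\varphi_1$, and $\chi_l\to m_\infty\chi$ pointwise. Dominated convergence gives $\Phi^{(l)}(u_0)\to m_\infty\Phi(u_0)$. Since $\eta(u_0)\neq0$, comparing (\ref{n1}) with (\ref{n2}) yields $m_\infty^2=\kappa(\theta)^2$. Thus $m_\infty=\kappa(\theta)$ and $B(u_0)=1$. \hfill$\square$

\section{Proof of Theorem~\ref{sector}}\label{last}

We now integrate $\chi^2$ instead of $\chi\psi_u$. Its primitive is Smirnov's function $H$ \cite{Sm}. It was compared with harmonic measure at $T_c$ in \cite{DHN}, and studied near $T_c$ in \cite{Pa}. We shall compare it with two explicit barriers.

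Put $\epsilon=J-J_c$, $p=\pi/\Theta>1/2$ and $p'=p-1/4$. By monotonicity in $J$ we may take $\epsilon$ small. The letters $c,C$ denote positive constants independent of $\epsilon$.

Let $U$ be a large open disc centred at the apex, whose boundary contains no lattice point and is tangent to no edge. We work in the state $\langle\cdot\rangle_U$ where the spins outside $U$ equal $+1$. If $A$ is a fixed odd set of vertices of the infinite component, Griffiths' inequalities give
\begin{equation}\label{GKS}
\langle\sigma_v\rangle_U\geq\langle\sigma_A\rangle_U\langle\sigma_A\sigma_v\rangle_U\geq c\,\langle\sigma_A\rangle_U\geq0 .
\end{equation}
In particular the choice of $v$ is immaterial, and we take a vertex of degree at most three.

\medskip

\noindent{\it Step 1.} We define $H$. Let $f$ be an open unit square meeting $U$, and let $\ell$ be a curve in $U$ from $U\setminus W$ to $f$. By flipping spins as before, $\langle\mu_\ell\rangle_U$ and $\langle\sigma_z\mu_\ell\rangle_U^2$ do not depend on the choice of $\ell$.

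Suppose that an edge $zz'$ of $G$ meets $U$ and separates $f$ from $f'$. Let $a,b$ be the values of $\langle\sigma_z\mu_\ell\rangle_U$ and $\langle\sigma_{z'}\mu_\ell\rangle_U$ in $f$, and $a',b'$ their values once $\ell$ is prolonged to $f'$. With $\mathsf C=\cosh2J$ and $\mathsf S=\sinh2J$,
\[
a'=\mathsf Ca\mp\mathsf Sb,\qquad b'=\mathsf Cb\mp\mathsf Sa,
\]
the lower sign occurring when $\ell$ crosses $zz'$ an odd number of times. Thus $a^2-a'^2=b^2-b'^2$.

We let $H(f')-H(f)$ be this quantity, and let $H(f')=H(f)$ across an edge not in $G$. These increments sum to zero around each lattice point of $U$. So they define $H$ on the squares meeting $U$, with $H=0$ on those meeting $U\setminus W$. For a vertex $z$ of $G$ in $U$ we put $H(z)=H(f)+a^2$, which does not depend on the adjacent square $f$. Then
\begin{equation}\label{incr}
H(f')-H(f)=-\mathsf S^2(a^2+b^2)\pm2\mathsf{CS}\,ab,\qquad
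H(z')-H(z)=\frac{a^2+a'^2-2\mathsf C\,aa'}{\mathsf S^2}.
\end{equation}

Every edge crossed by the circle $\partial U$ has an endpoint outside $U$, where the spin is $+1$. So $H(f)+\langle\mu_\ell\rangle_U^2$ is constant along the circle, and
\begin{equation}\label{circle}
H(f)=1-\langle\mu_\ell\rangle_U^2\in[0,1]\quad\text{if $f$ meets }\partial U .
\end{equation}
If moreover the four edges of $f$ belong to $G$, then $H(f)\geq c$. Indeed, in the high-temperature expansion of $\langle\mu_\ell\rangle_U$, adding the boundary of $f$ modulo two reverses the sign of a term and changes its weight by a bounded factor.

\medskip

\noindent{\it Step 2.} We derive three inequalities. They all rest on the bound $\sum_{i=1}^da_{i-1}a_i\leq\cos(\pi/d)\sum_{i=1}^da_i^2$, valid when $a_d=-a_0$.

Let $f\subset U$ have its four edges in $G$, and choose $\ell$ crossing exactly one of them. Let $a_1,\dots,a_4$ be the values at its corners. By (\ref{incr}), the sum of the four increments is at most $-\mathsf S(2\mathsf S-\sqrt2\,\mathsf C)\sum a_i^2$. As $2\mathsf S-\sqrt2\,\mathsf C\geq c\epsilon$,
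\begin{equation}\label{i1}
\sum_{f'\sim f}[H(f')-H(f)]\leq-c\epsilon\sum_{f'\sim f}|H(f')-H(f)| .
\end{equation}

Let $z\in U$ be a vertex of degree $d$, at distance more than $2$ from $\partial U$. When $\ell$ turns around $z$, the quantity $\langle\sigma_z\mu_\ell\rangle_U$ takes successive values $a_0,\dots,a_d=-a_0$. By (\ref{incr}), the sum of the increments at $z$ is at least $2\mathsf S^{-2}(1-\mathsf C\cos(\pi/d))\sum a_i^2$.

If $d=4$, this is at least $-C\epsilon\sum a_i^2$. An increment vanishes only if $a_i=e^{\pm2J}a_{i-1}$, so the four increments vanish together only if all the $a_i$ do. By compactness $\sum a_i^2\leq C\sum|H(z')-H(z)|$, whence
\begin{equation}\label{i2}
\sum_{z'\sim z}[H(z')-H(z)]\geq-C\epsilon\sum_{z'\sim z}|H(z')-H(z)| .
\end{equation}
If $d\leq3$, a square at $z$ meets $U\setminus W$. Then $H(z)=\langle\sigma_z\rangle_U^2$ is one of the $a_i^2$, and
\begin{equation}\label{i3}
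\sum_{z'\sim z}[H(z')-H(z)]\geq c\,H(z).
\end{equation}

\noindent{\it Step 3.} We prove the upper bound. Give $U$ the radius $\delta_0/\epsilon$, where $\delta_0$ is a small constant. Take polar coordinates $(r,\varphi)$ whose axis is the bisector of $W$ and whose pole lies behind the apex. Then $|\varphi|\leq\Theta/2$ on $W$, and we can arrange that $r\geq r_0$ there, for a large constant $r_0$. Let
\[
V=r^p\cos p\varphi+r^{p-1/2}\cos p'\varphi+\epsilon^{1/2}r^{p+1/2}q(\varphi),\qquad q=\tfrac14-\cos^2p\varphi-4p\cos p\varphi .
\]
We have $\cos p'\varphi\geq c$ and $q''+(p+1/2)^2q\leq-p^2$. So on $W\cap U$, for $\delta_0$ small,
\[
V\geq c\,\big(r^{p-1/2}+\epsilon^{1/2}r^{p+1/2}\big),\qquad\Delta V\leq-c\,\big(r^{p-5/2}+\epsilon^{1/2}r^{p-3/2}\big),
\]
and the derivatives of $V$ of order $j\leq3$ are $O(r^{p-j})$. By Taylor's formula, for $r_0$ large and $\delta_0$ small, $V$ satisfies the strict opposites of (\ref{i2}) and (\ref{i3}).

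Suppose that $H/V$ reaches a positive maximum $\Lambda$ at a vertex $z$ at distance more than $2$ from $\partial U$. Then $H(z')-H(z)\leq\Lambda[V(z')-V(z)]$ for $z'\sim z$. Since $t\mapsto t+C\epsilon|t|$ is increasing, $V$ would satisfy (\ref{i2}) or (\ref{i3}) at $z$, which is impossible.

At the other vertices, $H\leq C$ by (\ref{circle}), the increments being bounded, and $V\geq c\epsilon^{-p}$. Hence $H\leq C\epsilon^pV$ at all vertices, and
\[
\langle\sigma_v\rangle^2\leq\langle\sigma_v\rangle_U^2=H(v)\leq C\epsilon^p .
\]

\noindent{\it Step 4.} We prove the lower bound. The disc $U$ is now arbitrarily large, and the pole of the coordinates is the apex. By (\ref{i1}), (\ref{circle}) and the minimum principle, $H\geq0$ on all squares. Let $\beta=\delta_0\epsilon$ with $\delta_0$ small, let $A_0$ be a large constant, and set on $W$
\[
V=\Big(\frac r{1+\beta r}\Big)^pY,\qquad Y=\cos p\varphi-X,\qquad X=A_0\,r^{-1/2}\cos p'\varphi .
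\]
With $s=1/(1+\beta r)$, one computes
\begin{align*}
r^2(rs)^{-p}\Delta V&=-(1-s)\big[p^2(1+s)+ps\big]Y+\big[p'^2-(p-\tfrac12)^2-p(1-s)\big]X,\\
r^2(rs)^{-p}\beta\,\partial_rV&=(1-s)pY+\beta rX/2 .
\end{align*}
As $\beta r\geq1-s$, it follows that on the set $\{Y>0\}$,
\[
\Delta V+(2p+1)\beta\,\partial_rV\geq cA_0\,(rs)^pr^{-5/2}.
\]
For $A_0$ large this set is far from the sides of $W$, and near it the third derivatives of $V$ are $O((rs)^pr^{-3})$.

Identify squares with their centres, denote by $\mathbf n$ the unit radial vector at $f$, and put
\[
\mathcal LF(f)=\sum_{f'\sim f}\Big[1+\frac{2p+1}2\,\beta\,(f'-f)\cdot\mathbf n\Big]\big[F(f')-F(f)\big].
\]
On the squares $f\subset U$ where $Y>0$, we have $\mathcal LV>0$ by Taylor's formula, and $\mathcal LH\leq0$ by (\ref{i1}). Where $Y\leq0$ we have $V\leq0\leq H$. On the squares with $Y>0$ that meet $\partial U$, we have $V\leq\beta^{-p}$ and $H\geq c$. The minimum principle gives $H\geq c\beta^pV$.

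Fix a square $f$ with $Y(f)>0$. Then $H(f)\geq c\epsilon^p$. On the other hand, $H(f)$ is a fixed finite sum of terms $\pm\langle\sigma_z\mu_\ell\rangle_U^2$, where $\ell$ may be chosen to cross only edges of the infinite component. Each $\sigma_z\mu_\ell$ is a bounded linear combination of odd products of spins. By (\ref{GKS}), $H(f)\leq C\langle\sigma_v\rangle_U^2$. Letting $U$ grow, we obtain $\langle\sigma_v\rangle^2\geq c\epsilon^p$. \hfill$\square$

\end{document}
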